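\documentclass[11pt]{article}

\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\proof}{\noindent{\em Proof.} }
\newcommand{\algocomment}[1]{{\sffamily /* #1 */}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\vol}{\mathop{\mathrm{vol}}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\capture{{\sffamily capture()}}
\def\reduce{{\sffamily reduce()}}
\def\exchange{{\sffamily exchange()}}

\begin{document}

\begin{center}
{\huge Colorful Choices and Tverberg Partitions} \\[4pt]
{\huge from Deterministic Samples of Streams} \\[8pt]
{\large Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
We give deterministic polynomial-time algorithms that come within a
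factor of two of the colorful Carath\'eodory theorem and of Tverberg's
theorem, with the dimension part of the input.  Given $2d+1$ sets of
rational points in $\RR^d$, each with the origin in its convex hull,
we choose one point from each set so that the origin is in the convex
hull of the chosen points.  Given only $d+1$ sets, we use at most two
points from each, where earlier algorithms used $\lceil\epsilon
d\rceil$.  This answers two questions of Mulzer and Stein.  As a
consequence, we split any $n$ points into $\lceil n/(2d+2)\rceil$
parts whose convex hulls intersect, improving on $\Omega(n/d^2)$
parts.  These results come from a merge-and-reduce algorithm that
samples an adaptively generated stream using $2d+1$ memory cells.  We
also prove that with $2d-2$ cells an exponentially long stream is
needed.
\end{abstract}

%=====================================================================
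\section{Introduction}
\label{sec:introduction}

Several basic theorems of discrete geometry promise an object that we
do not know how to find efficiently in high dimensions.  Say that a
point set {\em captures} the origin if the origin lies in its convex
hull.  B\'ar\'any's {\em colorful Carath\'eodory
theorem}~\cite{barany} states that if each of $d+1$ sets in $\RR^d$,
the {\em color classes}, captures the origin, then so does some {\em
colorful choice}, a set with at most one point from each class.  It
implies {\em Tverberg's theorem}~\cite{tverberg,sarkaria}, that any
$n$ points in $\RR^d$ can be split into $\lceil n/(d+1)\rceil$ parts
whose convex hulls share a point.  The shared point is a
multi-dimensional analogue of the median, and the partition is an
easily checked proof that it lies deep in the data.

The usual way to look for a colorful choice is by pivoting: one keeps
a colorful set and repeatedly swaps in a point that brings its hull
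closer to the origin.  A swap may gain very little, and no polynomial
bound on the number of swaps is known.  It is therefore natural to ask
how much slack makes the problem easy.  We may allow more classes, or
several points from each class, or fewer parts in a Tverberg
partition.  We show that a factor of two is enough in all three cases.

Our approach has an analogue in data streams.  Bagchi, Chaudhary, Eppstein,
and Goodrich~\cite{bceg} maintain a small weighted sample of a
geometric stream by alternately {\em merging} samples and {\em
reducing} the result, following the static method of
Matou\v{s}ek~\cite{matousek}.  Because their sample is deterministic,
its guarantee holds for every stream, even one that is chosen by
looking at the sample.  The same is true of ours.  We generate a
long stream of input points, each chosen to correct the current
sample, and we identify each memory cell with a color.  Whenever a
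reduce step discards a point, its color becomes available again.  A
bound on memory thus becomes a bound on the number of colors.

\subsection{Related Work on Colorful Choices and Tverberg Partitions}

B\'ar\'any and Onn~\cite{baranyonn} began the algorithmic study of
colorful choices and asked for a polynomial-time algorithm.  For
points of roughly unit length, their pivoting methods get within
distance $\epsilon$ of the origin in $O(\epsilon^{-2})$ steps.  If the
hull of every class contains a ball of radius $\rho$ about the origin,
they solve the problem exactly, in time polynomial in $1/\rho$ and the
input length.  In general $\rho$ may be exponentially small or zero.
Meunier, Mulzer, Sarrabezolles, and Stein~\cite{mmss} placed the
problem in $\mathrm{PPAD}\cap\mathrm{PLS}$.

Mulzer and Stein~\cite{mulzerstein} call a set {\em $m$-colorful} if
it has at most $m$ points from each class.  For every fixed
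$\epsilon>0$ they find a $\lceil\epsilon d\rceil$-colorful set that
captures the origin in polynomial time.  Given $\Theta(d^2\log d)$
classes, they find a colorful choice in time $d^{O(\log d)}$.  They
ask whether an $O(1)$-colorful set, or even an $o(d)$-colorful one,
can be found in polynomial time, and whether a colorful choice can be
found in polynomial time when polynomially many classes are available.

For Tverberg partitions, Miller and Sheehy~\cite{millersheehy} obtain
$\lceil n/(2(d+1)^2)\rceil$ parts in time $n^{O(\log d)}$, and Mulzer
and Werner~\cite{mulzerwerner} obtain $\lceil n/(4(d+1)^3)\rceil$
parts in time $d^{O(\log d)}n$.  Har-Peled and Zhou~\cite{hpz} gave
randomized algorithms that are polynomial in both $n$ and $d$, with up
to $\Omega(n/(d^2\log d))$ parts.  Improving on Clarkson et
al.~\cite{cemst}, Cherapanamjeri~\cite{cherapanamjeri} finds a point
of Tukey depth $\Omega(n/d)$ in randomized polynomial time.  Greedily
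removing simplices that contain this point gives $\Omega(n/d^2)$
parts.  This is the best polynomial-time bound that we know of, and it
falls short of Tverberg's theorem by a factor of order $d$.

We borrow several ideas from
optimization.  Our stream follows the perceptron
rule~\cite{novikoff}, and combining such a rule with Carath\'eodory
pivots goes back to B\'ar\'any and Onn~\cite{baranyonn}.  Speeding up
the perceptron by repeatedly changing the norm is the idea behind
rescaling algorithms for linear programming~\cite{dunaganvempala,dvz}.
We change the norm by volume-increasing basis exchanges, as in the
construction of barycentric spanners~\cite{awerbuchkleinberg}.
Vaidya's cutting-plane method~\cite{vaidya} is close in spirit, since
it retains only $O(d)$ of its cuts, though with a larger constant.  We
have not seen it applied to colorful problems.

\subsection{Our Results}

We find a colorful choice that captures the origin given $2d+1$
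classes, and a $2$-colorful set that captures the origin given $d+1$
classes (Theorem~\ref{thm:colorful}).  This answers both questions of
Mulzer and Stein.  We then find Tverberg partitions with $\lceil
n/(2d+2)\rceil$ parts (Theorem~\ref{thm:tverberg}), and draw
consequences for colored partitions, Tukey depth, and simplicial
depth.  All of the algorithms are deterministic, return exact
solutions, and make no assumption of general position.  They rest on
one streaming algorithm (Theorem~\ref{thm:stream}), whose memory we
show to be optimal up to two cells (Theorem~\ref{thm:lower}).

Throughout, the input is rational, and polynomial time means time
polynomial in its length in bits.  Our algorithms are not strongly
polynomial.  We also do not resolve the problem of B\'ar\'any and Onn,
in which there are $d+1$ classes and only one point may be taken from
each.

%=====================================================================
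\section{Preliminaries on Weighted Samples}
\label{sec:preliminaries}

Fix integers $d\ge1$ and $U\ge2$.  Until
Section~\ref{sec:applications}, a {\em point} is an element of $\ZZ^d$
whose coordinates are at most $U$ in absolute value.  Two copies of
the same point are treated as different objects.  We write
$\Delta=(dU)^d$.  A square matrix of order at most $d$, with entries
at most $U$ in absolute value, has determinant at most
$d!\,U^d\le\Delta$ in absolute value.  We use the standard facts that
rational linear systems and linear programs can be solved in
polynomial time~\cite{schrijver}.  In particular, we can test whether
a set captures the origin and, if it does, write the origin as a
convex combination of at most $d+1$ of its points.

A {\em weighted set} $X$ is a finite set of points in which each point
$p$ has a positive rational weight $\gamma(p)$.  For a rational-valued
function $c$ on the points, we define
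\[
\sigma(X)=\sum_{p\in X}\gamma(p)\,p,
\qquad
c(X)=\sum_{p\in X}\gamma(p)\,c(p).
\]
The samples of~\cite{bceg} are $\epsilon$-approximations, which nearly
preserve the weight of every range in a given family.  Ours preserve
different statistics.  A weighted set $A$ is a {\em $c$-sample} of $X$
if it consists of points of $X$, possibly with new weights, and
\[
\sigma(A)=\sigma(X), \qquad c(A)\ge c(X).
\]
It is immediate that $c$-samples obey the same two composition rules
as $\epsilon$-approximations.

\begin{observation}[Merge Step]\label{ob:merge}
If $X_1$ and $X_2$ are disjoint and $A_i$ is a $c$-sample of $X_i$ for
$i=1,2$, then $A_1\cup A_2$ is a $c$-sample of $X_1\cup X_2$.
\end{observation}

\begin{observation}[Reduce Step]\label{ob:reduce}
A $c$-sample of a $c$-sample of $X$ is a $c$-sample of $X$.
\end{observation}

Small samples are provided by the usual proof of Carath\'eodory's
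theorem.  We repeat it because we need to keep track of denominators.

\begin{lemma}\label{lm:reduce}
If the weighted set $X$ does not capture the origin, then it has a
$c$-sample whose points are linearly independent.  The sample is
obtained by a sequence of\/ {\em eliminations}.  Each elimination
takes polynomial time, removes at least one point, and multiplies a
common denominator of the weights by an integer at most $\Delta$.
\end{lemma}

\proof
Suppose that the points are dependent, and take a minimal dependent
subset.  By Cramer's rule it has a dependence $\sum_p\delta_pp=0$
whose coefficients are integers, not all zero, with
$|\delta_p|\le\Delta$.  Put $\delta_p=0$ for the other points.
Negating $\delta$ if necessary, we may assume that
$\sum_p\delta_pc(p)\ge0$.  Some $\delta_p$ is negative, since
otherwise $X$ would capture the origin.  Let
\[
t=\min\{\gamma(p)/|\delta_p| : \delta_p<0\},
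\]
replace each weight $\gamma(p)$ by $\gamma(p)+t\delta_p$, and remove
the points of weight zero.  The result is a $c$-sample with fewer
points.  If $N$ was a common denominator and the minimum is attained
at $q$, then $N|\delta_q|$ is a common denominator of the new weights.
By Observation~\ref{ob:reduce} we may repeat this until the points are
independent.
\qed

The next lemma will force our algorithm to stop.  It says that weights
cannot become very large, relative to the weighted sum, unless the
origin is captured.

\begin{lemma}\label{lm:weight}
If the weighted set $X$ does not capture the origin, then its total
weight is at most $d\Delta\|\sigma(X)\|_\infty$.
\end{lemma}

\proof
Assume that $X$ is nonempty.  A hyperplane strictly separates $X$ from
the origin, so the polyhedron $\{y:\ip{y}{p}\ge1\mbox{ for all }p\in
X\}$ is nonempty.  A minimal face of it is the solution set of some of
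the equations $\ip{y}{p}=1$.  Choose a largest nonsingular square
submatrix of this system, set the remaining variables to zero, and
solve by Cramer's rule.  This gives a vector $y$ in the polyhedron
with $\|y\|_\infty\le\Delta$.  Hence
$\sum_p\gamma(p)\le\ip{y}{\sigma(X)}\le d\Delta\|\sigma(X)\|_\infty$.
\qed

%=====================================================================
\section{Some Additional Tools for Changing the Norm}
\label{sec:frames}

We shall build a sample whose weights grow while its sum stays fixed,
until Lemma~\ref{lm:weight} is violated.  The weights may have to
become exponentially large, so adding points of a fixed size would be
too slow.  Instead, we set aside part of the sample to serve as a unit
of measurement, and we let that unit grow.

A {\em frame} is a weighted set $F=\{f_1,\ldots,f_k\}$ of $k\ge1$
linearly independent points.  Let $V$ be the $d\times k$ matrix with
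columns $v_i=\gamma(f_i)f_i$.  The {\em volume} of the frame is
$\vol(F)=\sqrt{\det(V^TV)}$, the $k$-dimensional volume of the
parallelepiped spanned by the $v_i$.  A rational vector $p$ in the
span of $F$ has {\em coordinates} $[p]\in\QQ^k$, defined by $p=V[p]$.
We measure it by
\[
c_F(p)=\|[p]\|_\infty .
\]
A frame can cancel any short vector by a small change in its own
weights, and it can be enlarged by any long one.  The following lemma
does both at once.

\begin{lemma}[Exchange Step]\label{lm:exchange}
Let $F$ be a frame with $k$ points.  Let $H$ be a weighted set of at
most $k$ further points in the span of $F$, and let $z$ be a rational
vector in that span.  Suppose that
\[
\|[z]\|_1\le 1/2 \qquad\mbox{and}\qquad c_F(H)\ge4k .
\]
By reweighting $F$ and then swapping one point of $F$ with one point
of $H$, we can obtain a frame $F'$ with the same span and a weighted
set $H'$ such that
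\[
\sigma(F')+\sigma(H')=\sigma(F)+\sigma(H)-z
\qquad\mbox{and}\qquad
\vol(F')\ge2\vol(F).
\]
\end{lemma}

\proof
All coordinates refer to the original frame.  Put $r=[z]$, and
multiply the weight of each $f_j$ by $1-r_j$.  The weights stay
positive, and $\sigma(F)$ decreases by $\sum_jr_jv_j=z$.

Since $|H|\le k$, there are a point $h\in H$ and an index $i$ with
$\gamma(h)\,|[h]_i|\ge4$.  Swap $h$ with $f_i$, each keeping its
current weight.  This does not change the combined sum.  The vectors
of the new frame have coordinates $\gamma(h)[h]$ and $(1-r_j)e_j$ for
$j\ne i$, where $e_j$ is the $j$th unit vector.  Taking the
determinant of these coordinates gives
\[
\frac{\vol(F')}{\vol(F)}
=\gamma(h)\,|[h]_i|\prod_{j\ne i}(1-r_j)
\ge4\,(1-\|r\|_1)\ge2 .
\]
In particular, the new vectors are independent and have the same span.
\qed

To meet the hypotheses of this lemma we need many vectors whose sum is
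short.  They come from the perceptron bound~\cite{novikoff}.

\begin{observation}\label{ob:drift}
Let $x_1,\ldots,x_t\in\RR^k$ satisfy $\|x_j\|_\infty\le\eta$ and
$\ip{x_1+\cdots+x_{j-1}}{x_j}\le0$ for every $j$.  Then
$\|x_1+\cdots+x_t\|_1\le k\eta\sqrt t$.
\end{observation}
Indeed, each term increases the squared Euclidean length of the sum by
at most $k\eta^2$, and the $\ell_1$ norm is at most $\sqrt k$ times
the Euclidean norm.

%=====================================================================
\section{Capturing the Origin in Adaptive Streams}
\label{sec:algorithm}

We work in the following model.  The algorithm has a fixed number of
{\em cells}, each of which is empty or holds one point.  It makes a
{\em request} by naming an empty cell and a vector $y\in\QQ^d$.  A
{\em source} then places in that cell a point $a$ with
$\ip{y}{a}\le0$.  Subject to this condition, the source may choose $a$
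in any way, with full knowledge of the past.  The algorithm may erase
cells and may remember whatever it likes, but a cell can be filled
only by a request.  The algorithm succeeds when the points currently
in its cells capture the origin.

\begin{theorem}\label{thm:stream}
There is a deterministic algorithm with $2d+1$ cells that succeeds
against every source after $O(d^7\log(dU))$ requests.  Its running
time is polynomial in $d$ and $\log U$.
\end{theorem}

The algorithm, \capture, stores a frame $F$ and a weighted set $H$ in
the span of $F$.  Its run is divided into {\em stages}, during each of
which the span is fixed.  A stage is divided into {\em phases}, during
each of which the frame is fixed.  In a phase we read a stream of
points, weight them so that they are short compared with the frame,
and keep a sample of them in $H$.  Each request opposes the sum $z$ of
the weighted points read so far in the phase.  After $t$ points, the
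size $c_F(H)$ of the sample has grown in proportion to $t$, while $z$
has grown only in proportion to $\sqrt t$.  Eventually an exchange
step becomes possible, and the volume of the frame doubles.

In~\cite{bceg} the reductions are arranged in a binary tree, to limit
the accumulation of error.  A reduction of a $c$-sample loses nothing,
so we can reduce after every point and keep a single sample.  Our only
loss is the reweighting of the frame at the end of a phase, and the
swap more than pays for it.

We use two subroutines.
\begin{itemize}
\item \reduce\ computes the sample of Lemma~\ref{lm:reduce}, and
  erases the cells of the points that it removes.
\item \exchange\ performs the step of Lemma~\ref{lm:exchange}.
\end{itemize}
Figure~\ref{fig:algorithm} gives the full specification.  Notice that
a point reaching the merge step is nonzero, since otherwise we would
have stopped.  Its weight is therefore well defined.

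\begin{figure}[ht]
\begin{center}
\fbox{
\begin{minipage}{0.94\textwidth}
\small
\begin{tabbing}
012\=012\=012\=012\=012\=\kill
{\bfseries \capture}\\
\>Request a point $a$, with $y=0$.  If $a=0$, stop.  Otherwise
  $F\leftarrow\{a\}$.\\
\>{\bfseries Start a stage:}\\
\>\>Erase $H$, and give every point of $F$ weight $1$.\\
\>\>$k\leftarrow|F|$,\quad $\eta\leftarrow1/(32k^3)$,\quad
  $T\leftarrow256k^4$.\\
\>\>Repeat the following phase:\\
\>\>\>$z\leftarrow0$.\\
\>\>\>Do $T$ times:\\
\>\>\>\>\algocomment{Read the next point of the stream}\\
\>\>\>\>Request a point $a$, with $y=V(V^TV)^{-1}[z]$.\\
\>\>\>\>If $F\cup H\cup\{a\}$ captures the origin, stop.\\
\>\>\>\>If $a$ is not in the span of $F$, add it to $F$ and start a
  new stage.\\
\>\>\>\>\algocomment{Merge}\\
\>\>\>\>$\gamma(a)\leftarrow$ the integer power of two with
  $\eta/2<\gamma(a)\,c_F(a)\le\eta$.\\
\>\>\>\>$H\leftarrow H\cup\{a\}$,\quad $z\leftarrow z+\gamma(a)\,a$.\\
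\>\>\>\>\algocomment{Reduce}\\
\>\>\>\>$H\leftarrow$ a $c_F$-sample of $H$, using \reduce.\\
\>\>\>\algocomment{Cancel $z$ and enlarge the frame}\\
\>\>\>$(F,H)\leftarrow$ the result of \exchange\ on $F$, $H$, and $z$.
\end{tabbing}
\end{minipage}
}
\end{center}
\caption{Algorithm for capturing the origin in an adaptive stream.}
\label{fig:algorithm}
\end{figure}

\paragraph{Correctness, Space, and Time.}
The algorithm stops only when it has succeeded.  Until then, every
stored set is a subset of one that has been found not to capture the
origin.  So Lemmas~\ref{lm:reduce} and~\ref{lm:weight} apply
throughout.

After a reduce step the points of $H$ are independent and lie in the
span of $F$, so $|H|\le k$.  An exchange changes neither $|F|$ nor
$|H|$.  At most $2k\le2d$ cells are therefore occupied when a request
is made, and $2d+1$ cells suffice.

Next we check that every exchange is legal.  For a point $a$ in the
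span of $F$, the vector $y$ of the request satisfies
\[
\ip{y}{a}=[z]^T(V^TV)^{-1}V^TV[a]=\ip{[z]}{[a]} .
\]
Hence the vectors $\gamma(a)[a]$ of a phase satisfy the hypotheses of
Observation~\ref{ob:drift}, and at all times
\begin{equation}\label{eq:drift}
\|[z]\|_1\le k\eta\sqrt T=1/2 .
\end{equation}
Let $H_0$ be the value of $H$ at the start of the phase, and let $X$
be the weighted set of all the points merged so far in the phase, so
that $z=\sigma(X)$.  By Observations~\ref{ob:merge}
and~\ref{ob:reduce}, $H$ is a $c_F$-sample of $H_0\cup X$.  Therefore
\begin{equation}\label{eq:sum}
\sigma(H)=\sigma(H_0)+z ,
\end{equation}
and at the end of the phase $c_F(H)\ge c_F(X)>T\eta/2=4k$.  Together
with (\ref{eq:drift}), this shows that Lemma~\ref{lm:exchange}
applies.

We can now count the phases of a stage.  Let $b$ be the value of
$\sigma(F)$ at the start of the stage, so that $\|b\|_\infty\le dU$.
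By (\ref{eq:sum}) and Lemma~\ref{lm:exchange}, at the start of every
phase we have
\[
\sigma(F)+\sigma(H)=b .
\]
Lemma~\ref{lm:weight} then bounds every weight by $d^2U\Delta$.  Each
frame vector $v_i$ thus has Euclidean length at most $G=(dU)^{d+3}$,
and $\vol(F)\le G^d$.  At the start of the stage $\vol(F)\ge1$,
because $\det(V^TV)$ is a positive integer.  Every completed phase at
least doubles the volume, so the stage has at most $d\log_2G$
completed phases, followed by one incomplete phase.  Each new stage
increases $k$, so there are at most $d$ stages.  The total number $R$
of requests therefore satisfies
\[
R\le1+d\,(d\log_2G+1)\cdot256d^4=O(d^7\log(dU)).
\]

\paragraph{Size of the Numbers.}
It remains to show that the weights have polynomially many bits.  We
first bound their magnitudes.  Within a phase, the stored weighted
points have sum $b+z$, and (\ref{eq:drift}) gives $\|z\|_\infty\le
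G/2$.  By Lemma~\ref{lm:weight}, no weight ever exceeds $2d\Delta G$.
In the other direction, for each frame point $f_i$ we have
\[
1\le\vol(F)\le\gamma(f_i)\cdot dU\cdot G^{k-1}\le\gamma(f_i)\,G^d ,
\]
so $\gamma(f_i)\ge G^{-d}$.  By Cramer's rule, the coefficients of a
point $a$ with respect to the unweighted points $f_1,\ldots,f_k$ are
at most $\Delta$ in absolute value.  Hence $c_F(a)\le\Delta G^d$, and
a merged point has $\gamma(a)>\eta/(2\Delta G^d)$.  Being a power of
two, $\gamma(a)$ is an integer multiple of $2^{-E}$, for a fixed
integer $E=O(d^2\log(dU))$.

Now maintain, for the analysis, a common denominator $N$ of all the
weights, starting each stage with $N=2^E$.  A merge leaves $N$
unchanged.  An elimination multiplies it by an integer at most
$\Delta$.  An exchange subtracts from the weights of $f_1,\ldots,f_k$
the coefficients of $z$ with respect to these points.  The vector
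$2^Ez$ is integral, so by Cramer's rule it is enough to multiply $N$
by the absolute value of one nonzero $k\times k$ minor of the matrix
with columns $f_1,\ldots,f_k$.  This is again at most $\Delta$.  There
are at most $R$ eliminations, since each removes a point, and at most
$R$ exchanges.  Thus $N\le2^E\Delta^{2R}$ at all times, and the
weights have polynomially many bits.

Every other number used by the algorithm is computed from the weights
and the points by solving a linear system or a linear program.  This
completes the proof of Theorem~\ref{thm:stream}.
\qed

%=====================================================================
\section{Applications}
\label{sec:applications}

To apply Theorem~\ref{thm:stream} we only have to supply a source.  A
set that captures the origin can answer any request, because for every
$y$ it contains a point $a$ with $\ip{y}{a}\le0$.  Our inputs are
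rational, but multiplying a point by a positive integer does not
affect which sets capture the origin.  So we may clear denominators,
after which $\log U$ is bounded by a constant times the length of the
input.  At the end, one linear program recovers a convex combination
of the original points.

\subsection{Colorful Choices}

\begin{theorem}\label{thm:colorful}
Let $C_1,\ldots,C_m\subset\QQ^d$ be finite sets, each of which
captures the origin.  In deterministic polynomial time we can find
\begin{enumerate}
\item a colorful choice that captures the origin, if $m\ge2d+1$;
\item a $2$-colorful set that captures the origin, if $m\ge d+1$.
\end{enumerate}
\end{theorem}

\proof
Number the cells from $1$ to $2d+1$ and run \capture.  For the first
part, answer a request for cell $j$ by scanning $C_j$ for a point $a$
with $\ip{y}{a}\le0$.  The stored points always come from different
classes, and when the algorithm stops they capture the origin.  For
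the second part, answer a request for cell $j$ from $C_{\lceil
j/2\rceil}$.  At most two stored points then come from any one class.
\qed

\paragraph{Matroids.}
The same argument handles constraints other than colors.  Suppose that
a finite set of rational points is the ground set of a matroid, given
by an independence oracle.  Suppose also that, for every independent
set $S$ with $|S|\le2d$, the points that extend $S$ to a larger
independent set capture the origin.  We answer each request with a
point that extends the stored set.  The stored set stays independent,
so in polynomial time we find an independent set that captures the
origin.  Matroid versions of the colorful theorems were introduced by
Kalai and Meshulam~\cite{kalaimeshulam}.

\subsection{Tverberg Partitions and Depth}

We use Sarkaria's reduction~\cite{sarkaria}, in the tensor form of
B\'ar\'any and Onn~\cite{baranyonn}.  For $r\ge2$, let
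$u_1,\ldots,u_{r-1}$ be the unit vectors of $\RR^{r-1}$, and let
$u_r=-(u_1+\cdots+u_{r-1})$.  For vectors $z_1,\ldots,z_r$ of a common
dimension, the $j$th column of the matrix $\sum_jz_ju_j^T$ is
$z_j-z_r$.  Hence
\begin{equation}\label{eq:tensor}
\sum_{j=1}^r z_ju_j^T=0
\quad\mbox{if and only if}\quad z_1=\cdots=z_r .
\end{equation}

\begin{theorem}\label{thm:tverberg}
Given $n$ points in $\QQ^d$, we can in deterministic polynomial time
partition them into $\lceil n/(2d+2)\rceil$ parts and find a point
that lies in the convex hull of every part.
\end{theorem}

\proof
Let $r=\lceil n/(2d+2)\rceil$.  The case $r=1$ is trivial, so assume
that $r\ge2$ and put $D=(r-1)(d+1)$.  Then $n\ge2D+1$.  For each input
point $p_i$, let $\hat p_i=(p_i,1)$, and form the class
\[
C_i=\{\hat p_iu_1^T,\ldots,\hat p_iu_r^T\}\subset\QQ^D .
\]
Its members sum to zero, so it captures the origin.
Theorem~\ref{thm:colorful} gives indices $j(i)$ and coefficients
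$\alpha_i\ge0$, not all zero, with $\sum_i\alpha_i\hat
p_iu_{j(i)}^T=0$.  For a class that is not used, we take $\alpha_i=0$
and choose $j(i)$ arbitrarily.  Put $p_i$ in part $j(i)$.  By
(\ref{eq:tensor}), the vectors
\[
z_j=\sum_{i:\,j(i)=j}\alpha_i\hat p_i,\qquad j=1,\ldots,r,
\]
are all equal.  Their last coordinates add up to $\sum_i\alpha_i>0$,
so the common last coordinate is positive.  Dividing by it expresses a
single point as a convex combination of each part.  Since $D<n$, the
running time is polynomial.
\qed

\paragraph{Colored Partitions.}
Sober\'on~\cite{soberon} proved that $(r-1)d+1$ classes of $r$ points
each in $\RR^d$ can be rearranged into $r$ sets, each with one point
from every class, whose convex hulls intersect.  With $2(r-1)d+1$
classes, his reduction now yields a polynomial-time algorithm.  Write
the $i$th class as $p_{i,1},\ldots,p_{i,r}$, with second indices taken
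modulo $r$, and let
\[
q_{i,s}=\sum_{j=1}^r p_{i,j+s}\,u_j^T\in\QQ^{(r-1)d},
\qquad s=1,\ldots,r .
\]
For each $i$ these $r$ vectors sum to zero.
Theorem~\ref{thm:colorful} gives shifts $s(i)$ and convex coefficients
$\alpha_i$ with $\sum_i\alpha_iq_{i,s(i)}=0$.  By (\ref{eq:tensor}),
the point $\sum_i\alpha_ip_{i,j+s(i)}$ is the same for all $j$.  We
take the points $p_{i,j+s(i)}$ as the $j$th set.

\paragraph{Tukey Depth.}
The Tukey depth of a point is the smallest number of data points in a
closed halfspace that contains it.  A point of depth $\lceil
n/(d+1)\rceil$ always exists.  Any closed halfspace that contains the
point of Theorem~\ref{thm:tverberg} contains a member of every part,
so this point has depth at least $\lceil n/(2d+2)\rceil$.  Depth of
this order was already attainable with
randomization~\cite{cherapanamjeri}.  Our algorithm is deterministic,
and its partition is a certificate of the depth that can be verified
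in polynomial time.

\paragraph{Simplicial Depth.}
The simplicial depth of a point counts the sets of $d+1$ data points
whose convex hulls contain it.  Following B\'ar\'any~\cite{barany},
apply the colorful Carath\'eodory theorem to any $d+1$ parts of our
partition, with the origin placed at their common point.  This gives
such a set with one point in each of the chosen parts, so different
choices of parts give different sets.  The point of
Theorem~\ref{thm:tverberg} therefore has simplicial depth at least
$\binom{\lceil n/(2d+2)\rceil}{d+1}$.

%=====================================================================
\section{A Lower Bound on the Number of Cells}
\label{sec:lowerbound}

With $d+1$ cells, Theorem~\ref{thm:stream} would solve the problem of
B\'ar\'any and Onn.  We show that no such improvement is possible in
the model of Section~\ref{sec:algorithm}.  Taking away just three of
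our cells makes the number of requests exponential in the number of
bits of a coordinate.

\begin{theorem}\label{thm:lower}
Let $d\ge2$.  There is a source against which no algorithm with at
most $2d-2$ cells, deterministic or randomized, succeeds within
$\lfloor U/2\rfloor$ requests.
\end{theorem}

For $1\le i\le d-1$ and $s\in\{-1,1\}$, say that a point has {\em
type} $(i,s)$ if it equals $se_i+\theta e_d$ for some integer
$\theta$.  The source uses only points of these $2d-2$ types.  It
keeps an integer vector $w=(w_1,\ldots,w_{d-1},1)$, initially $e_d$,
and maintains the invariant that $\ip{w}{a}>0$ for every stored point
$a$.  While this holds, the stored points do not capture the origin.

When a request $y$ is made, one cell is empty, so at most $2d-3$
points are stored.  Some type is therefore missing.  Call it $(i,-s)$,
and consider the point
\[
p=se_i-(sw_i+1)\,e_d ,
\]
which has type $(i,s)$ and satisfies $\ip{w}{p}=-1$.
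\begin{itemize}
\item If $\ip{y}{p}\ge0$, the source returns $-p$ and leaves $w$
  alone.  The answer is legal, and $\ip{w}{-p}=1$.
\item If $\ip{y}{p}<0$, the source returns $p$ and adds $2s$ to $w_i$.
  This raises by $2$ the inner product of $w$ with every point of type
  $(i,s)$, so that now $\ip{w}{p}=1$.  The only inner products that it
  lowers are those with points of type $(i,-s)$, and none of these is
  stored.
\end{itemize}
The invariant is preserved in both cases, and erasing a cell cannot
break it.  Before the $j$th request, every $|w_i|$ is at most
$2(j-1)$.  The coordinates of the $j$th answer are thus at most $2j-1$
in absolute value, which is less than $U$ for $j\le U/2$.
\qed

Theorem~\ref{thm:lower} concerns algorithms that see the classes only
through requests and cannot recover a discarded point.  It does not
imply that colorful choices are hard to find when the classes are
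listed explicitly.  It does show that any polynomial-time algorithm
for at most $2d-2$ classes must use more than the ability of each
class to answer requests.

{\footnotesize\raggedright
}

\end{document}
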